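\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\GL}{{\rm GL}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bT}{{\bf T}}
\newcommand{\NP}{{\rm NP}}
\newcommand{\AM}{{\rm AM}}
\newcommand{\coAM}{{\rm coAM}}
\newcommand{\GeomIso}{{\sc Geom\-Iso}}
\newcommand{\Proof}{\medskip\noindent{\sc Proof:} }
\newcommand{\Method}{\medskip\noindent{\sc Method:} }
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\PROBLEM}[1]{\bigskip\noindent\hspace*{.5em}\parbox{5.3in}{#1}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

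\title{Isomorphism over Algebraically Closed Fields\\ via Short Chains of Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Qiao and Zhang recently placed Cayley-table group isomorphism in polynomial time by way of
tensor isomorphism over finite fields. They asked whether tensor isomorphism over $\C$ is in
$\AM\cap\coAM$. We show that it is, with no number-theoretic hypothesis. Over the algebraic closure
of a finite field we show that the problem is in $\NP\cap\coAM$, although every isomorphism may need a
field of exponential degree. The results apply equally to algebras, forms and arbitrary systems of tensors.
They come from a theorem on finite linear groups: any two elements of a coset are joined by
polynomially many steps through nilpotent subgroups.
\end{abstract}

\section{Introduction}
\label{intro}

For almost fifty years, isomorphism of groups of order $n$ given by Cayley tables was stuck at time
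$n^{O(\log n)}$. Luks \cite{Luk15} reached polynomial time when composition series are prescribed,
by lifting isomorphisms through the series one layer at a time. Qiao and Zhang \cite{QZ26} have now done
so without prescribed series. At the center of their work is {\it tensor isomorphism}, which is
equivalent to isomorphism of algebras, of cubic forms, and of many other structures \cite{GQ23}.

Over a finite field, tensor isomorphism is in $\NP\cap\coAM$ for the same reasons as graph isomorphism
\cite{GMW91,GS86}. An isomorphism can be written down, and an orbit is a finite set whose size can be
certified. Neither reason survives over an algebraically closed field, which is where algebras and
forms are usually classified. There the known upper bounds treat the problem as a general system of polynomial
equations. Over $\C$ this gives $\AM$ by a theorem of Koiran \cite{Koi96}, which assumes the Generalized
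Riemann Hypothesis, and membership in $\AM\cap\coAM$ is posed as an open problem in \cite[\S1.6]{QZ26}.
In positive characteristic we know of no earlier bound inside the polynomial hierarchy.

We treat all of these problems together. A {\it tensor space\/} $V$ for $\GL_n$ is a direct sum of tensor
products of symmetric and exterior powers of the natural module and of duals of such powers. It is
written in the monomial basis. Let $D\ge2$ bound its degree, so that $g$ acts by integer polynomials of
degree at most $D$ in the entries of $g$ and $g^{-1}$.

\PROBLEM{\GeomIso\\[.5ex]
\hspace*{1em}{\sc Given:} A finite field or number field $k$; a tensor space $V$ for $\GL_n$;\\
\hspace*{4.7em}elements $T,T'\in V(k)$, listed by their coordinates.\\[.5ex]
\hspace*{1em}{\sc Question:} Is there $g\in\GL_n(\bar k)$ with $gT=T'$?}

\noindent
The field is given by a defining polynomial, and $n$ and $D$ are counted in unary. For a number field
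the answer is the same over $\C$ as over $\bar k$.

\begin{theorem}
\label{char0}
{\sl Over number fields, \GeomIso\ is in $\AM\cap\coAM$.}
\end{theorem}

\begin{theorem}
\label{charp}
{\sl Over finite fields, \GeomIso\ is in $\NP\cap\coAM$.}
\end{theorem}

An element of $V$ is a tuple of tensors. Adding projections to the tuple restricts $g$ to
$\GL_{n_1}\times\cdots\times\GL_{n_j}$, and an auxiliary space with an inclusion map prescribes a subspace.
So the theorems cover tensors, associative and Lie algebras, matrix spaces, linear codes and projective
hypersurfaces, with or without fixed flags. For groups given by Cayley tables, they cover isomorphism of
the group algebras over $\overline{\F}_p$. Unitary and real orthogonal equivalence follow in \S\ref{compact}.
By \cite{BHZ87}, none of these problems is NP-hard unless the polynomial hierarchy collapses.

\medskip
The obstacle is visible in a small example. Let $T$ consist of the product $e_ie_i=e_{i+1}$ on $k^n$
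(other products being zero), the coordinate projections, and the vector $e_n$. Let $T'$ have $ce_n$ instead.
The isomorphisms are the matrices ${\rm diag}(t,t^2,t^4,\dots,t^{2^{n-1}})$ with $t^{2^{n-1}}=c$.
If $|k|\equiv1\pmod4$ and $c$ is a nonsquare, then $t$ has degree $2^{n-1}$ over $k$.
One can nevertheless test for a {\it diagonal\/} isomorphism without writing it down. We prove that this
device, used repeatedly and in varying bases, is always enough.

For finite $k$, let $k_d$ be the extension of degree $d$. Say that $T,T'\in V(k)$ are {\it $d$-linked\/} if
there are $g,g'\in\GL_n(k_d)$ and a diagonal $s\in\GL_n(\bar k)$ with $sgT=g'T'$.

\begin{theorem}
\label{chains}
{\sl Let $k$ be finite, and let $T,T'\in V(k)$ be isomorphic over $\bar k$. There is a chain
$T=T^{(0)},T^{(1)},\dots,T^{(m)}=T'$ in $V(k)$, with $m\le(nD)^{O(1)}$, in which each consecutive pair is
$d$-linked for some $d\le(nD)^{O(1)}$.}
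\end{theorem}

The implied constants are absolute. By Galois descent, Theorem~\ref{chains} is a statement about one coset of
a finite group of matrices. We formulate that statement in \S\ref{key} and show how it lifts along a normal
series. The layer-by-layer plan is in the spirit of \cite{Luk15}. The simple groups, and the choice of a
good series, are dealt with in \S\ref{groups}, using the Classification of Finite Simple Groups.
Theorem~\ref{chains} is proved in \S\ref{twists}, and the protocols are in \S\ref{protocols}.

These are results about certificates. We obtain no faster algorithm for finding an isomorphism, and no bound
for equivalence under $\GL_n(\mathbb R)$ or $\GL_n(\Q)$.

\bigskip\noindent
{\bf Notation.}

\medskip
Logarithms are to base 2. For a prime $\ell$ and an element $x$ of a finite group, $x_\ell$ and $x_{\ell'}$
are the commuting powers of $x$, of $\ell$-power order and of order prime to $\ell$, whose product is $x$.
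The $\ell$-part of an integer $a$ is $a_\ell$. The identity component of an algebraic group $A$ is $A^\circ$.
Algebraic groups are identified with their groups of points over the algebraic closure.
For background we refer to \cite{Hup67} on finite groups and to \cite{MT11} on groups of Lie type.

\section{The key subproblem}
\label{key}

Let $N$ be a finite normal subgroup of a group $E$, and let $X$ be a coset of $N$.

\medskip\noindent
{\bf Definition.} A {\it step\/} goes from $x\in X$ to an $N$-conjugate of $ux$, where $u$ lies in a nilpotent
subgroup $Q\le N$ that is normalized by $x$.

\medskip
Since $ux$ also normalizes $Q$, steps are reversible. They define a graph on the $N$-conjugacy classes
in $X$. Let $\delta(X)$ be its diameter plus one, and let $\delta(N)$ be the supremum of $\delta(X)$ over all
$E$ and $X$. We may always take $E=N\langle x\rangle$. We may also take $E$ finite, by factoring out a central
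subgroup $\langle x^j\rangle$ that meets $N$ trivially. If $N$ is nilpotent then $\delta(N)\le2$.

Our goal in \S\S\ref{key}--\ref{groups} is

\begin{theorem}
\label{diam}
{\sl If $H$ is a finite subgroup of $\GL_n(K)$, for any field $K$ and $n\ge2$, then $\delta(H)\le n^{O(1)}$.}
\end{theorem}

\begin{remark}{\rm
If $x$ induces an inner automorphism of $N$, then $X$ contains an element centralizing $N$, and every element
is one step from that one. The difficulty is entirely in outer automorphisms. In the application, $x$ is the
Frobenius map, over which we have no control.}
\end{remark}

\subsection{Lifting steps from $N/M$}

\begin{lemma}
\label{lift}
{\sl If $M\le N$ is normal in $E$, then $\delta(X)\le\delta(M)\,\delta(N/M)$.}
\end{lemma}

\Proof
We first lift one step $\bar x\to\bar u\bar x$, taken through a nilpotent subgroup $R/M$ of $N/M$. Let $E_0$ be a
minimal subgroup with $E_0M=R\langle x\rangle$. By minimality, $E_0\cap M$ lies in the Frattini subgroup of $E_0$.
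The group $Q=E_0\cap R$ is normal in $E_0$ and is nilpotent modulo $E_0\cap M$. By Gasch\"utz's theorem
\cite[III.3.5]{Hup67}, $Q$ is nilpotent. Preimages in $E_0$ of $\bar x$ and $\bar u\bar x$ differ by an element of $Q$,
so they are one step apart.

Now take a path in $X/M$ with at most $\delta(N/M)$ vertices, and lift each of its steps. At each vertex, the point
of arrival and the point of departure lie, after conjugation, in one coset of $M$. Join them inside that coset
by a path with at most $\delta(M)$ vertices. \QED

\begin{lemma}
\label{product}
{\sl If $N$ is a direct product of nonabelian simple groups $S_i$, then $\delta(N)\le\max_i\delta(S_i)$.}
\end{lemma}

\Proof
Steps in different $x$-orbits of factors can be taken simultaneously, so assume that $x$ permutes $S_1,\dots,S_b$
cyclically. Every class in $Nx$ contains an element $sx$ with $s\in S_1$. The map $sx\mapsto sx^b$ gives a bijection
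with the $S_1$-classes in $S_1x^b$, and $(sx)^b$ acts on $S_1$ as $sx^b$ does. If $sx^b$ normalizes a nilpotent
$Q\le S_1$, then $sx$ normalizes the direct product of the $b$ conjugates of $Q$ under its powers. So every step in
$S_1x^b$ comes from a step in $Nx$. \QED

\subsection{Connectivity}

The next argument is a version for cosets of the familiar fact that the spectrum of the character ring is
connected \cite[\S11.4]{Se77}. It gives no useful bound on the diameter, but it will save us from having
to construct paths explicitly.

\begin{lemma}
\label{connected}
{\sl
\begin{enumerate}[\rm (i)]
\item Elements $x,y\in X$ with $x_{\ell'}=y_{\ell'}$ are at most one step apart.
\item The graph on $X$ is connected. In particular $\delta(N)\le|N|$.
\end{enumerate}}
\end{lemma}

\Proof
Put $z=x_{\ell'}$ and $C=C_N(z)$. The elements of $X$ with $\ell'$-part $z$ are the products $zv$, where $v$ is an
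$\ell$-element of the coset $Cx_\ell$. Let $P$ be a Sylow $\ell$-subgroup of $L=C\langle x_\ell\rangle$ containing $x_\ell$.
As $L=PC$, each such $v$ is $C$-conjugate to an element of $(P\cap C)x_\ell$. Since $x$ normalizes $P\cap C$, this proves (i).

Let $\nu$ be the number of these $v$. We claim that $|C|_\ell$ divides $\nu$. By Frobenius's theorem, the number of
$\ell$-elements in a finite group is divisible by the $\ell$-part of its order. This proves the claim if $L=C$.
If $|L:C|=\ell^j>1$, apply the theorem to $L$ and to its subgroup of index $\ell$ containing $C$. The number of
$\ell$-elements outside that subgroup is then divisible by $\ell^{j-1}|C|_\ell$. This number is $(\ell-1)\ell^{j-1}\nu$,
because powers prime to $\ell$ permute the generating cosets of $L/C$ transitively. The claim follows.

So the set of $y\in X$ with $y_{\ell'}$ conjugate to $z$ under $N$ has size $|N:C|\,\nu$, a multiple of $|N|_\ell$. By (i),
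the elements in a connected component form a union of such sets. This holds for every $\ell$, so their number
is divisible by $|N|=|X|$. \QED

\section{The groups that turn up}
\label{groups}

\subsection{Simple groups}
\label{simple}

For a simple group $S$ of Lie type, let $r(S)$ be the rank of the underlying algebraic group. For the other
nonabelian simple groups put $r(S)=1$.

\begin{proposition}
\label{simplebound}
{\sl $\delta(S)=O(r(S)^3)$ for every nonabelian finite simple group $S$.}
\end{proposition}

Lemma~\ref{connected}(ii) disposes of any finite list of groups. If $S$ is alternating, then $\Out(S)$ is a 2-group.
Taking $E\le{\rm Aut}(S)$, we have $x_{2'}\in S$, so $x$ is one step from $x_2$. Any two 2-elements of the coset are
one step apart by Lemma~\ref{connected}(i). Thus $\delta(S)\le4$.

It remains to consider $S=\bG_\sigma/Z(\bG_\sigma)$. Here $\bG$ is a simple, simply connected algebraic group of rank $r$,
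and $\bG_\sigma$ is the group of fixed points of a Steinberg endomorphism $\sigma$. We use the following facts
\cite[\S\S1.15, 2.1, 2.5]{GLS98}.
\begin{itemize}
\item Every automorphism of $S$ is induced by a bijective endomorphism $\tau$ of $\bG$ commuting with $\sigma$.
\item The bijective endomorphisms of $\bG$ generate a group which is infinite cyclic modulo the automorphisms
of $\bG$ as an algebraic group. Its elements of positive degree are Steinberg endomorphisms.
\end{itemize}
By the first, it is enough to bound $\delta(\bG_\sigma\tau)$. Let $x\in\bG_\sigma\tau$. By the second, the abelian
group $\langle\sigma,x\rangle$ acting on $\bG$ has generators $\phi,\gamma$, where $\phi$ is a Steinberg endomorphism
and $\gamma$ is an algebraic automorphism. This change of generators is borrowed from Shintani descent \cite{Sh76}.

A subgroup is called {\it $x$-stable\/} if both $x$ and $\sigma$ preserve it. Let $\bH\le\bG$ be connected,
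reductive and $x$-stable. Call $x$ {\it isotropic in\/} $\bH$ if $\bH$ has a nontrivial connected unipotent $x$-stable
subgroup. By the Borel--Tits construction \cite{BT71}, $\bH$ then has a proper $x$-stable parabolic subgroup.

\begin{lemma}
\label{torus}
{\sl If $x$ is not isotropic in $\bH$, then $\bH$ has an $x$-stable maximal torus.}
\end{lemma}

\Proof
Let $\bT$ be maximal among the $x$-stable tori of $\bH$, and let ${\bf D}$ be the derived group of $C_\bH(\bT)$.
Suppose ${\bf D}\ne1$. An algebraic automorphism of a connected nonsolvable group has infinitely many fixed
points \cite[10.12]{St68}. Hence ${\bf C}=C_{\bf D}(\gamma)^\circ$ is nontrivial. It is $x$-stable, so it is not
unipotent. By the Lang--Steinberg theorem it has a $\phi$-stable maximal torus $\bT_1\ne1$. As $\gamma$ centralizes
$\bT_1$, the torus $\bT\bT_1$ is $x$-stable, and it is larger than $\bT$ because $\bT\cap{\bf D}$ is finite.
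This contradiction shows that $C_\bH(\bT)$ is a torus, so $\bT$ is a maximal torus. \QED

\begin{lemma}
\label{isotropic}
{\sl If $\bH$ is not a torus, then $O(\dim\bH)$ steps in $\bH_\sigma x$ lead from $x$ to an element that is
isotropic in $\bH$.}
\end{lemma}

\Proof
Call $y\in\bH_\sigma x$ {\it reducible\/} if $\bH$ has a proper $y$-stable connected reductive subgroup that is
not a torus. By induction on $\dim\bH$, it is enough to reach, in a bounded number of steps, an element that is
isotropic or reducible. Such an element exists in the coset: the $\sigma$-stable Borel subgroups of $\bH$ are
conjugate under $\bH_\sigma$, so some element of the coset preserves one of them. By Lemma~\ref{connected}, there is
a shortest path from $x$ to such an element.

We may assume that $x$ is not reducible. Then $\bH$ is semisimple, and $\langle\sigma,x\rangle$ permutes its simple
components transitively. Each vertex $y$ before the end of the path has a $y$-stable maximal torus $\bT$, by
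Lemma~\ref{torus}. We shall show:
\begin{enumerate}[(a)]
\item these tori fall into a bounded number of $\bH_\sigma$-classes;
\item two elements of $\bH_\sigma x$ preserving one such torus are a bounded distance apart.
\end{enumerate}
Together these bound the length of a shortest path.

Fix a simple component, with root system $\Phi$ and Weyl group $W$. Let $w$ be the permutation of $\Phi$ induced by
the least power of $\sigma$ that preserves the component. The $W$-class of $w$ determines the class of $\bT$ on the
$\sigma$-orbit of that component \cite[\S25.1]{MT11}. It then determines the class of $\bT$ itself, since $y$
preserves $\bT$, is transitive on the $\sigma$-orbits, and lies in a fixed coset of $\bH_\sigma$. Moreover
$N_{\bH_\sigma}(\bT)/\bT_\sigma$ is a direct product of copies of $C_W(w)$.

If $\Phi$ has rank at most 8, there are boundedly many choices for $w$, and $|C_W(w)|$ is bounded.
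Otherwise $\Phi$ is classical. The stabilizer of the component in $\langle\sigma,y\rangle$ induces an abelian group
$\Delta$ of automorphisms of $\Phi$, containing $w$. As $y$ is not reducible, $\Delta$ preserves no proper nonempty
closed subsystem. In types $B$ and $C$ the long roots would be one, so $\Phi$ has type $A_{m-1}$ or $D_m$, and $\Delta$
acts by signed permutations of $m$ coordinates. The action on the coordinates is transitive and primitive. Otherwise
the roots supported in a suitable invariant subset, or within the blocks of a system of imprimitivity,
would form such a subsystem.

Since $\Delta$ is abelian, $m$ is prime and $\Delta$ acts on the coordinates as a cyclic group of order $m$.
Therefore $w$ is a signed $m$-cycle, or else $w=\pm1$. This leaves at most four classes, and proves (a).
In the first case $C_W(w)$ is abelian. In the second it is $W$, which is $S_m$ or $2^{m-1}.S_m$.

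In all cases $N_{\bH_\sigma}(\bT)/\bT_\sigma$ has a characteristic series of bounded length whose factors are nilpotent,
or are direct products of simple groups that are alternating or of bounded order. The two elements in (b) lie
in one coset of $N_{\bH_\sigma}(\bT)$. So (b) follows from Lemmas \ref{lift} and \ref{product}. \QED

\noindent
{\sc Proof of Proposition~\ref{simplebound}:}
Let ${\bf P}$ be an $x$-stable parabolic subgroup, initially $\bG$, with unipotent radical ${\bf U}$. Its $\sigma$-stable
Levi complements are conjugate under ${\bf U}_\sigma$. So after one step through ${\bf U}_\sigma$, the element $x$
preserves a Levi complement ${\bf L}$. Unless ${\bf P}$ is a Borel subgroup, Lemma~\ref{isotropic} applies to ${\bf L}$.
After $O(r^2)$ further steps, $x$ preserves a proper parabolic subgroup of ${\bf L}$, and hence a parabolic subgroup of
$\bG$ smaller than ${\bf P}$.

At most $r$ such rounds bring us to an element preserving a $\sigma$-stable Borel subgroup ${\bf B}$. These subgroups are
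conjugate under $\bG_\sigma$, and the elements of our coset preserving a given one form a coset of ${\bf B}_\sigma$.
As ${\bf B}_\sigma$ is nilpotent-by-abelian, Lemma~\ref{lift} joins any two of them in three steps. \QED

\subsection{Linear groups}
\label{linear}

Lemma~\ref{lift} multiplies the costs of the layers in a series. We can afford $O(\log n)$ layers of bounded cost,
but simple factors of large rank cost more. We therefore allow such factors only at sparse positions in the series.

Call a finite group a {\it $\rho$-layer\/} if, modulo its Fitting subgroup, it is a (possibly empty) direct product of
nonabelian simple groups $S$ with $r(S)\le\rho$. By Lemmas \ref{lift} and \ref{product} and
Proposition~\ref{simplebound}, a $\rho$-layer has $\delta=O(\rho^3)$.

Let $\rho_i$ be the largest power of 2 dividing $i$. A group {\it fits\/} an interval $I$ of positive integers if it has a
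normal series whose factors, from the bottom up, are $\rho_i$-layers for $i\in I$. Trivial factors are allowed.
The class of $\rho$-layers is closed under normal subgroups, quotients and subdirect products. Hence so is the class of
groups fitting $I$. Taking each term as small as possible, from the top down, makes the series characteristic.

Let $\lambda(H)$ be the least $s$ such that $H$ fits {\it every\/} interval of $s$ integers. Then $\lambda$ is subadditive
in extensions and does not increase in normal subgroups. For a subdirect product it is at most the maximum over
the factors. A $\rho$-layer has $\lambda\le2\rho$.

\begin{lemma}
\label{schedule}
{\sl There are absolute constants $c_0,c$ with the following properties.
\begin{enumerate}[\rm (i)]
\item A permutation group $H$ of degree $n$ has $\lambda(H)\le c\log n$.
\item A finite completely reducible $H\le\GL_n(K)$, with $K$ algebraically closed, has a normal $c_0n$-layer $H_0$
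with $\lambda(H/H_0)\le c\log n$. If $H$ is irreducible and primitive, $H_0$ can be taken to be the generalized
Fitting subgroup $F^*(H)$.
\end{enumerate}}
\end{lemma}

\Proof
A simple group with a nontrivial projective representation of degree $n$ has $r(S)\le c_0n$. One with a nontrivial
permutation representation of degree $n$ has $r(S)=O(\log n)$. Also $\Out(S)$ is solvable of bounded derived
length. See \cite[Ch.~5]{KL90} for these facts. We prove (i) and (ii) together by induction on $n$, the case $n=1$
being trivial. Note that (ii) gives, for any finite linear group $J$ of degree $d<n$,
\begin{equation}
\label{small}
\lambda(J)\le 1+2c_0d+c\log d.
\end{equation}
The 1 accounts for the kernel of the action on the composition factors, which is nilpotent.

Intransitive and reducible groups are subdirect products of groups of smaller degree. Suppose $H$ permutes $b>1$
blocks of degree $a=n/b$ transitively, with kernel $M$, and choose the blocks minimal. Then $M$ is a subdirect product of
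normal subgroups of the primitive groups induced on the blocks by their stabilizers. In case (ii), let $H_0$ consist of the
elements of $M$ that act on each block through $F^*$ of that primitive group. In either case we obtain the bound
$c\log a+c\log b$.

A primitive permutation group has either an elementary abelian socle, with a linear quotient of degree at most $\log n$,
or a socle $S^j$ with $j\le\log n$ and quotient inside $\Out(S)\wr S_j$.

In a primitive linear group, every abelian normal subgroup is central. The Fitting subgroup modulo the center is a product
of elementary abelian groups of orders $\ell^{2a}$, with $\ell^a\le n$. There are at most $\log n$ components.
An element that is trivial on those elementary abelian groups, and inner on the product of the components, lies
in $F^*(H)$. So $H/F^*(H)$ is a subdirect product of linear groups of degree at most $2\log n$ and of one further group.
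The latter is an extension of a solvable group of bounded derived length by a permutation group of degree at
most $\log n$.

For primitive groups with $n\ge8$, induction and (\ref{small}) thus give the bound $c_1\log n+c\log(2\log n)$, where $c_1$
does not depend on $c$. Since $\log(2\log n)\le\frac78\log n$, this is at most $c\log n$ when $c\ge8c_1$.
For $n<8$ the groups $H$ in (i), and $H/F^*(H)$ in (ii), have bounded order. \QED

\noindent
{\sc Proof of Theorem~\ref{diam}:}
Extend $K$ to its algebraic closure. Put $s=\lfloor c\log n\rfloor$, and choose a power of two $m=O(n)$ exceeding $c_0n$
and $s$. The kernel of $H$ on the composition factors of $K^n$ is nilpotent. By Lemma~\ref{schedule}(ii), $H$ fits the
interval $[m-1,m+s]$: that kernel takes position $m-1$, and $H_0$ takes position $m$. For $1\le i\le s$ we have
$\rho_{m+i}=\rho_i$, and $\rho_1\cdots\rho_s\le2^s$. By Lemma~\ref{lift},
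$$
\delta(H)\;\le\;\prod_{i=m-1}^{m+s}O(\rho_i^3)\;\le\;m^3\,2^{O(s)}\;=\;n^{O(1)}.
$$
\vspace*{-5ex}

\QED

\section{Chains of twists}
\label{twists}

In this section $k=\F_q$ has characteristic $p$, and $F$ is the map raising coordinates to the $q$th power.
For $T\in V(k)$, let $A\le\GL_n(\bar k)$ be the stabilizer of $T$, and put $\Gamma=A/A^\circ$.
The group $A$ is defined by equations of degree at most $D$ in the $2n^2$ entries of $g$ and $g^{-1}$.
So B\'ezout's inequality gives
\begin{equation}
\label{bezout}
|\Gamma|\le D^{2n^2}.
\end{equation}

\subsection{A reminder on Lang's theorem}
\label{lang}

Lang's theorem \cite{La56} says that $g\mapsto g^{-1}F(g)$ is surjective on every connected $F$-stable algebraic group.
For $u\in A$, choose $g\in\GL_n(\bar k)$ with $g^{-1}F(g)=u$. Then $T_u=gT$ lies in $V(k)$. It is the {\it twist\/} of $T$
by $u$, and is determined up to $\GL_n(k)$. Writing $uF$ for an element of $A\rtimes\langle F\rangle$, we have the following
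standard properties.
\begin{itemize}
\item Every element of $V(k)$ isomorphic to $T$ over $\bar k$ is a twist of $T$.
\item The twist depends only on the $A$-conjugacy class of $uF$. If $u\in A^\circ$, it is $T$ itself.
\item Conjugation by $g$ carries the action of $uF$ on $A$ to the action of $F$ on the stabilizer of $T_u$.
For $v\in A$, the twist of $T_u$ by $gvg^{-1}$ is $T_{vu}$.
\item If $(uF)^d=vF^d$, then $g^{-1}F^d(g)=v$. So over $k_d$, the tensor $T_u$ is the twist of $T$ by $v$.
\end{itemize}

\begin{lemma}
\label{linkcrit}
{\sl Suppose $(uF)^d=vF^d$, where $v$ lies in $A^\circ$ or is diagonal in some basis of $k_d^{\,n}$.
Then $T$ and $T_u$ are $d$-linked.}
\end{lemma}

\Proof
Apply Lang's theorem to $A^\circ$, or to the torus that is diagonal in the given basis. We get an element $s$ of that
group with $s^{-1}F^d(s)=v$. Then $gs^{-1}$ is fixed by $F^d$, so lies in $\GL_n(k_d)$, and it maps $sT$ to $T_u$.
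In the first case $sT=T$. In the second, $s$ is conjugate under $\GL_n(k_d)$ to a diagonal matrix. \QED

\subsection{Twisting by a group of prime power order}

\begin{proposition}
\label{primetwist}
{\sl Let $Q\le A$ be a finite $F$-stable $\ell$-group, and let $u\in Q$. Then $T$ and $T_u$ are $d$-linked
for some $d\le(nD)^{O(1)}$.}
\end{proposition}

\Proof
Work for the moment in $Q\rtimes\langle F\rangle$, regarding $F$ as an automorphism of $Q$ of finite order.
By the Schur--Zassenhaus theorem, $(uF)_{\ell'}$ is $Q$-conjugate to $F_{\ell'}$. After conjugating $uF$, we may therefore
assume that $F_{\ell'}$ fixes $u$. Replace $Q$ by the group of fixed points of $F_{\ell'}$. Now $F$ acts on $Q$ with
$\ell$-power order. We may assume $Q\ne1$.

\medskip\noindent
{\bf Case 1: $\ell\ne p$.}
Let $B$ be maximal among the abelian normal subgroups of $Q$ that are $F$-stable. Then $C_Q(B)=B$. Otherwise
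$C_Q(B)/B$ would meet the center of the $\ell$-group $Q\langle F\rangle/B$, and $B$ could be enlarged.

The group $B$ is diagonalizable over $\bar k$. Its eigenspaces, at most $n$ in number, are permuted by $Q$ and by $F$.
Let $e$ be the order of $q$ modulo $\ell$. Since $F$ fixes an element of order $\ell$ in $Q$, the prime $\ell$ divides
$|\GL_n(k)|$, and so $e\le n$. On the characters of $B$, the map $F^e$ acts through its action on $B$, combined with raising to the
power $q^e$. These two actions commute and have $\ell$-power order. Hence $Q$ and $F^e$ generate an $\ell$-group of permutations
of the eigenspaces. Its exponent is some $\ell^j\le n$.

Put $d=e\ell^j\le n^2$, and write $(uF)^d=vF^d$ with $v\in Q$. Both $F^d$ and $(uF)^d$ preserve every eigenspace. The first fact
shows that the eigenspaces have bases over $k_d$. The two together show that $v$ preserves every eigenspace, so that
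$v\in C_Q(B)=B$. Lemma~\ref{linkcrit} applies.

\medskip\noindent
{\bf Case 2: $\ell=p>Dn$.}
The element $u$ is unipotent. For $t\in\bar k$, put $u^t=\sum_{j<n}\binom tj(u-1)^j$. The coordinates of $u^tu^{-t}-1$ and of
$u^tT-T$ are polynomials in $t$ of degree less than $p$. They vanish on $\F_p$, hence identically. So $1$ and $u$ lie on a
connected subset of $A$, and $u\in A^\circ$. We may take $d=1$.

\medskip\noindent
{\bf Case 3: $\ell=p\le Dn$.}
Let $J$ be the $\bar k$-span of the elements $z-1$, $z\in Q$. It is an $F$-stable algebra with $J^n=0$.
Let $Q_t$ be the image of $Q\cap(1+J^t)$ in $\Gamma$. These groups are $F$-stable, and
$$
[Q_s,Q_t]\le Q_{s+t},\qquad z^p\in Q_{pt}\ \text{ for } z\in Q_t,\qquad Q_n=1.
$$
Each $Q_t/Q_{t+1}$ is an $\F_p$-space of dimension at most $a=\lceil 2n^2\log D\rceil$, by (\ref{bezout}), on which $F$ is
unipotent. Choose $p^i$ with $a\le p^i<pa$. Then $\alpha=F^{p^i}$ is trivial on all of these quotients. Thus, for $t\ge2$, the
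$t$th term of the lower central series of $Q_1\rtimes\langle\alpha\rangle$ lies in $Q_t$.

Modulo $A^\circ$, write $(uF)^{p^i}=z\alpha$ with $z\in Q_1$. Choose a power $m$ of $p$ with $n\le m<pn$.
The Hall--Petrescu formula \cite[III.9.4]{Hup67} gives
$$
z^m\alpha^m=(z\alpha)^m\,c_2^{\binom m2}c_3^{\binom m3}\cdots c_m,\qquad c_t\in Q_t .
$$
The exponent $\binom mt$ is divisible by $m/t_p$. So each correction factor lies in $Q_m=1$, as does $z^m$.
Hence $(z\alpha)^m=\alpha^m$. For $d=p^im\le p^2an$, this says that $(uF)^d=vF^d$ with $v\in A^\circ$.
Lemma~\ref{linkcrit} applies again. \QED

\subsection{Assembling the chain}

\noindent
{\sc Proof of Theorem~\ref{chains}:}
For $n=1$ every isomorphism is diagonal, so let $n\ge2$. Write $T'=T_h$ with $h\in A$. The images of $h$ under the powers of $F$
have entries in one finite field. They generate a finite $F$-stable subgroup $H\le A$. By Theorem~\ref{diam}, $n^{O(1)}$ steps
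lead from $F$ to $hF$ in the coset $HF$. Each vertex of this path gives a twist of $T$.

By the third property in \S\ref{lang}, a step replaces the current tensor by its twist by some $u$ in a finite nilpotent
$F$-stable subgroup $Q$ of its stabilizer. Perform this twist one component $u_\ell$ at a time. The Sylow subgroups of $Q$
centralize one another, so each remains stable as the other components are applied. If $\ell$ does not divide $|\Gamma|$,
then $u_\ell$ lies in the identity component and changes nothing. By (\ref{bezout}), at most $2n^2\log D$ primes remain.
Proposition~\ref{primetwist} supplies one link for each of them. \QED

\begin{remark}{\rm
The order of $H$ is not bounded in terms of $n$ and $D$, and no element of $H$ appears in the chain. This is why we
needed a bound in Theorem~\ref{diam} that depends only on the dimension.}
\end{remark}

\section{Isomorphism and non-isomorphism}
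\label{protocols}

\subsection{Finite fields}

The test for diagonal equivalence is a standard use of integer linear algebra. Compare \cite{BDMWW21} for
torus orbits in characteristic zero.

\begin{lemma}
\label{diagonal}
{\sl For $T,T'$ over a finite field, it can be decided in polynomial time whether some diagonal matrix over the
algebraic closure maps $T$ to $T'$.}
\end{lemma}

\Method
A diagonal matrix $s$ multiplies the $j$th coordinate by a monomial $s^{\omega_j}$, with $\omega_j\in\Z^n$ known.
Check that $T$ and $T'$ have the same support. For $j$ in the support, we need $s^{\omega_j}=T'_j/T_j$.
The group $\bar k^*$ is divisible, so any homomorphism to it from a subgroup of $\Z^n$ extends to $\Z^n$.
Hence $s$ exists iff $\prod_j(T'_j/T_j)^{c_j}=1$ whenever $\sum_jc_j\omega_j=0$ with $c_j\in\Z$.
Compute a basis for the lattice of these relations \cite{KB79}, and test each member by repeated squaring. \QED

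Membership in NP follows. The certificate is the chain of Theorem~\ref{chains}, together with a field $k_d$
and matrices $g,g'\in\GL_n(k_d)$ for each link. Lemma~\ref{diagonal} verifies the links.

For non-isomorphism we count. Let $O(T)$ be the set of {\it all\/} elements of $V(k)$ that are isomorphic to $T$
over $\bar k$. We have just shown that membership in this set is in NP.

\begin{lemma}
\label{count}
{\sl Suppose $q\ge100n^2$, and let $t=\dim A$. Then
$$
0.95\,q^{n^2-t}\le|O(T)|\le1.05\,q^{n^2-t},\qquad 0.95\,q^t\le|A(k)|\le1.05\,|\Gamma|\,q^t .
$$}
\end{lemma}

\Proof
A connected linear algebraic group of dimension $t$ over $k$ has between $(q-1)^t$ and $(q+1)^t$ rational points
\cite[Lemma 3.5]{No87}. This gives the second pair of inequalities. By Lang's theorem, the $\GL_n(k)$-orbits in $O(T)$
correspond to the $\Gamma$-classes in the coset $\Gamma F$ \cite[Theorem 21.11]{MT11}. The stabilizer of $T_u$ in $\GL_n(k)$
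has order $|C_\Gamma(uF)|$ times the number of rational points of a connected group of dimension $t$. The sum of
$1/|C_\Gamma(uF)|$ over the classes is 1. So $|O(T)|$ lies between $(q-1)^{n^2}/(q+1)^t$ and $(q+1)^{n^2}/(q-1)^t$. \QED

\noindent
{\sc Proof of Theorem~\ref{charp}:}
It remains to give a protocol for non-isomorphism. Replace $k$ by an extension of polynomial degree so that
$q\ge100n^2D^{2n^2}$. Merlin can supply the defining polynomial.

\medskip\noindent
{\bf Step 1.} Merlin names one of $T,T'$, with stabilizer $A$, and an integer $0\le t\le n^2$.

\medskip\noindent
{\bf Step 2.} Merlin proves the two lower bounds
$$
|A(k)|\ge0.9\,q^t,\qquad |O(T)\cup O(T')|\ge1.8\,q^{n^2-t}.
$$

\Method
Both sets have NP membership tests, so the Goldwasser--Sipser protocol \cite{GS86} applies. With high probability it
accepts a true lower bound and rejects one that is too large by a fixed factor greater than 1.

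If $T$ and $T'$ are not isomorphic over $\bar k$, Merlin names the one whose stabilizer has the larger dimension, and
takes $t$ to be that dimension. The sets $O(T)$ and $O(T')$ are disjoint, so both bounds hold by Lemma~\ref{count}.

If they are isomorphic, then $O(T)=O(T')$. When $t>\dim A$, Lemma~\ref{count} and (\ref{bezout}) give $|A(k)|\le0.02\,q^t$.
When $t\le\dim A$, the union has at most $1.05\,q^{n^2-t}$ elements. Either way Arthur rejects with high probability.
The protocol has a bounded number of rounds, which suffices for AM \cite{BM88}. \QED

\subsection{Number fields}

We reduce modulo a random prime. Because we pass to $\overline{\F}_p$ rather than $\F_p$, almost every prime
preserves the answer, and no density theorem is needed beyond a lower bound on the number of primes.

We use two known estimates for a system of integer polynomials. Suppose the number of variables, the number of
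equations, the degrees, and the bit lengths of the coefficients are all at most $s$.
\begin{itemize}
\item If the system has no complex solution, then the ideal it generates over $\Z$ contains a nonzero integer with at
most $2^{s^{O(1)}}$ bits \cite{KPS01}.
\item If it has a complex solution, then it has one whose coordinates are roots of nonzero integer polynomials whose
coefficients have at most $2^{s^{O(1)}}$ bits \cite{Koi96}.
\end{itemize}
Neither estimate depends on the Riemann Hypothesis.

\medskip\noindent
{\sc Proof of Theorem~\ref{char0}:}
Let $k=\Q[z]/(f)$, where $f\in\Z[z]$ is monic and irreducible. Multiplying $T$ and $T'$ by the same integer, we may
assume that their coordinates lie in $\Z[z]$. Consider the system
$$
f(z)=0,\qquad gh=1,\qquad gT=T'
$$
in $z$ and the entries of $g$ and $h$, where $h$ is used for $g^{-1}$ in the action. Its parameter $s$ is polynomial in the
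input length. It has a complex solution iff $T$ and $T'$ are isomorphic over $\bar k$.

If there is no solution, let $\Delta$ be the integer in the first estimate. For $p\nmid\Delta$ there is no solution over
$\overline{\F}_p$. If there is a solution, take one as in the second estimate, and let $\Delta$ be the product of the leading
coefficients. For $p\nmid\Delta$, its coordinates are integral at every place of $\overline\Q$ above $p$. Given any irreducible factor
$f_1$ of $f$ modulo $p$, some such place sends $z$ to a root of $f_1$. Reducing there gives an isomorphism over
$\overline{\F}_p$.

So, for $p\nmid\Delta$ and every $f_1$, the reduced instance over $\F_p[z]/(f_1)$ has the same answer as the original.
At most $2^{s^{O(1)}}$ primes divide $\Delta$. Hence a random prime of a suitable polynomial length avoids them with
probability at least $0.99$. Arthur chooses $p$ and $f_1$ using public coins, and then runs the appropriate protocol from
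Theorem~\ref{charp}. \QED

\subsection{Compact groups}
\label{compact}

\begin{corollary}
{\sl Equivalence of elements of $V(\Q(i))$ under the unitary group ${\rm U}(n)$, and of elements of $V(\Q)$ under the real
orthogonal group ${\rm O}(n)$, are in $\AM\cap\coAM$. The same holds for products of such groups.}
\end{corollary}

\Proof
We use the classical fact that invariant real polynomials separate the orbits of a compact linear group, and extend to
invariants of its complexification. Thus real tensors are equivalent under ${\rm O}(n)$ iff they are equivalent under
${\rm O}(n,\C)$. Adding the standard bilinear form to the tuple makes this an instance of \GeomIso.

For ${\rm U}(n)$, let $T^\dagger\in V^*$ be the functional obtained from $T$ by the standard invariant Hermitian form.
An invariant real polynomial in $T$ extends to a $\GL_n(\C)$-invariant polynomial on $V\oplus V^*$, evaluated at
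$(T,T^\dagger)$. So $T$ and $T'$ are unitarily equivalent iff $(T,T^\dagger)$ and $(T',T'^\dagger)$ are equivalent under
$\GL_n(\C)$. For products, add the coordinate projections. Now apply Theorem~\ref{char0}. \QED

\end{document}
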